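\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Poi}{Poi}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\aN}{\mathfrak a_N}
\newcommand{\de}{\,\mathrm d}
\newcommand{\bE}{\mathbf E}\newcommand{\bP}{\mathbf P}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
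\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}\newcommand{\cV}{\mathcal V}
\newcommand{\BEC}{\mathrm{BEC}}\newcommand{\Bog}{\mathrm{Bog}}\newcommand{\rB}{\mathrm B}
\newcommand{\Zr}{Z_{\mathrm{ref}}}
\newcommand{\tO}{\widetilde O}
\newcommand{\one}{\mathbf 1}
\newcommand{\hp}{\mathsf p}

\begin{document}

\title{Expansion of the free energy of the Bose gas in the Gross--Pitaevskii limit at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a Bose gas with $N$ particles on the unit torus in the Gross--Pitaevskii limit, at temperatures on the scale of the critical one. We prove the lower bound that matches the upper bound of Boccato, Deuchert and Stocker for the grand canonical free energy, and we compute the next term, which is of the order $N^{1/3}\ln N$. The remainder is $O(N^{1/3})$, uniformly across the phase transition and for every repulsive radial interaction of finite range, including hard spheres. In the condensed phase we also obtain the distribution of the condensate and the canonical free energy.
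\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

\subsection{Background and summary}

The Gross--Pitaevskii (GP) limit describes a dilute Bose gas whose interaction energy per particle is comparable to the spectral gap of the container. At zero temperature it is well understood. The ground state energy and Bose--Einstein condensation (BEC) were established in \cite{LSY,LS}, and Bogoliubov's prediction for the excitation spectrum in \cite{BBCS}. In the thermodynamic limit, a Bogoliubov correction to the free energy has been proved at temperatures far below the critical one \cite{HHNST,HHST}.

On the scale of the critical temperature a positive fraction of the particles is excited, and less is known. The first order effect of the interaction was determined in \cite{Sei,Yin,BBCD} in the thermodynamic limit and in \cite{DSY,DS} in the GP limit. On the unit torus, \cite{DS} gives the canonical free energy up to $o(N)$. Since the temperature is of the order $N^{2/3}$, this does not resolve the Bogoliubov theory proposed by Lee and Yang \cite{LY}.

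Boccato, Deuchert and Stocker \cite{BDS} identified the terms of the orders $N^{2/3}\ln N$ and $N^{2/3}$ in the grand canonical free energy. They proved an upper bound with remainder $O(N^{7/12})$ for potentials in $L^3$. Caporaletti and Deuchert \cite{CD} extended it to hard cores, with remainder $O(N^{11/18})$. Both papers conjecture a matching lower bound up to $o(N^{2/3})$. For smooth mean-field interactions the analogous expansion, and an approximation of the Gibbs state, were obtained by Deuchert, Nam and Napi\'orkowski \cite{DNN}; see also \cite{DNR}. Related derivations of classical field theories at the critical point can be found in \cite{LNR,FKSS,NZZ}. To our knowledge, no lower bound with a remainder better than $o(N)$ has been available in the GP limit.

In this article we prove the conjecture and determine the exact size of the remainder in the condensed phase. We write the partition function as a single integral over coherent states. Its integrand is positive, so that estimates for the Gibbs state allow us to discard large fields. For the remaining fields the integrand is the partition function of a very dilute gas of Brownian paths, which has a convergent Mayer expansion. This leads to a weakly coupled $\Phi^4_3$ integral, and gives the upper and the lower bound at once.

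\subsection{Notation}

We write $A\lesssim B$ or $A=O(B)$ for bounds whose constant depends only on the interaction and on a compact set containing the parameter $\kappa$ below, and $A\sim B$ if $A\lesssim B\lesssim A$. A term is $O(N^{-\infty})$ if it is $O(N^{-k})$ for all $k$. Throughout, $N$ is large.

We fix $\delta=1/100$ and a small number $\eta>0$. The symbols $A\preceq B$ and $A=\tO(B)$ mean $|A|\lesssim N^{c\eta}B$ with a numerical constant $c$. They are used finitely many times, and $\eta$ is chosen such that always $c\eta<\delta/10$.

\subsection{Fock space and Hamiltonian}

Let $\Lambda=\mathbb R^3/\mathbb Z^3$, $\Lambda^*=2\pi\mathbb Z^3$ and $\Lambda_+^*=\Lambda^*\setminus\{0\}$. Other side lengths follow by scaling. On the bosonic Fock space over $L^2(\Lambda)$, with number operator $\cN$, we consider
\begin{equation}
\cH=\bigoplus_{n\ge0}H_n,\qquad H_n=\sum_{i=1}^n-\Delta_i+\sum_{i<j}v_N(d(x_i,x_j)),\qquad v_N=N^2v(N\,\cdot).
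\end{equation}
Here $d$ is the distance on $\Lambda$, and $v:[0,\infty)\to[0,\infty]$ is measurable and supported in $[0,R_0]$. For unbounded $v$, the operator $e^{-tH_n}$ is the limit of the semigroups with potentials $\min\{v,k\}$ as $k\to\infty$. If $\mathfrak a$ is the scattering length of $v$, then $v_N$ has scattering length $\aN=\mathfrak a/N$ and range $R=R_0/N$. The annihilation operators are denoted by $a(f)$, $a_p$ ($p\in\Lambda^*$) and $a_x$ ($x\in\Lambda$).

\subsection{Free energy and Gibbs state}

At temperature $T=1/\beta$ we define
\begin{equation}
Z_n=\Tr e^{-\beta H_n},\qquad Z(\mu)=\sum_ne^{\beta\mu n}Z_n,\qquad G_\mu=Z(\mu)^{-1}e^{-\beta(\cH-\mu\cN)}.
\end{equation}
The grand canonical free energy is $F(\beta,N)=\mu N-T\ln Z(\mu)$, where $\mu$ is determined by $\Tr[\cN G_\mu]=N$. For this $\mu$ we write $G=G_\mu$. If $N$ is an integer, the canonical free energy is $F^{\mathrm c}(\beta,N)=-T\ln Z_N$.

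\subsection{The ideal Bose gas on the torus}

Let $\mu_0<0$ solve $\sum_{p\in\Lambda^*}(e^{\beta(p^2-\mu_0)}-1)^{-1}=N$, and put $\lambda_0=e^{\beta\mu_0}$ and $N_0=\lambda_0/(1-\lambda_0)$. We always take
\begin{equation}
\beta=\kappa\beta_{\mathrm c},\qquad \beta_{\mathrm c}=\frac1{4\pi}\Big(\frac{N}{\zeta(3/2)}\Big)^{-2/3}.
\end{equation}
Then $T\sim N^{2/3}$, $\lambda_0\gtrsim1$ and $N_0/N\to[1-\kappa^{-3/2}]_+$. For $\kappa<1$ one has $N_0\sim1$. The free energy of the ideal gas is $F_0=F_0^{\BEC}+F_0^+$ with
\begin{equation}
F_0^{\BEC}=T\ln(1-\lambda_0)+\mu_0N_0,\qquad F_0^+=T\sum_{p\in\Lambda_+^*}\ln\big(1-\lambda_0e^{-\beta p^2}\big)+\mu_0(N-N_0).
\end{equation}
Its partition functions are denoted by $Z_n^0$ and $Z^0=\sum_n\lambda_0^nZ_n^0$.

\subsection{Main results}

The effective theory of the condensate introduced in \cite{BDS} is given by
\begin{equation}
g^{\BEC}(z)=\frac{e^{-\beta(4\pi\aN|z|^4-\mu^{\BEC}|z|^2)}}{Z^{\BEC}},\qquad F^{\BEC}=-T\ln Z^{\BEC}+\mu^{\BEC}N_0 .
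\end{equation}
Here $Z^{\BEC}$ makes $g^{\BEC}$ a probability density with respect to $\mathrm dz=\pi^{-1}\mathrm dx\,\mathrm dy$ on $\mathbb C$, and $\mu^{\BEC}$ is fixed by $\int|z|^2g^{\BEC}\de z=N_0$. We also define
\begin{equation}
F^{\Bog}=-\frac1{2\beta}\sum_{p\in\Lambda_+^*}\Big[\frac{16\pi\aN N_0}{p^2}-\ln\Big(1+\frac{16\pi\aN N_0}{p^2}\Big)\Big],\qquad
F^{\log}=-\frac83\,\frac{\aN^2N_0}{\beta^2}\ln N .
\end{equation}

\begin{theorem}\label{thm:main}
Let $v:[0,\infty)\to[0,\infty]$ be measurable, compactly supported and not almost everywhere zero. In the limit $N\to\infty$, $\beta=\kappa\beta_{\mathrm c}$, we have
\begin{equation}\label{eq:main}
F(\beta,N)=F_0^++8\pi\aN N^2+\min\big\{F^{\BEC}-8\pi\aN N_0^2,\,F_0^{\BEC}\big\}+F^{\Bog}+F^{\log}+O(N^{1/3}),
\end{equation}
uniformly for $\kappa$ in compact subsets of $(0,\infty)$.
\end{theorem}

The first four terms are those of \cite[Theorem~1.1]{BDS}. Because of the uniformity, $\kappa$ may approach $1$ at any rate. Away from the critical point the formula simplifies.

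\begin{corollary}\label{cor}
Under the same assumptions, for fixed $\kappa>1$,
\begin{equation}\label{eq:cor}
F(\beta,N)=F_0^++4\pi\aN(2N^2-N_0^2)+\frac{\ln(4\beta\aN)}{2\beta}+F^{\Bog}+F^{\log}+O(N^{1/3}).
\end{equation}
For fixed $\kappa<1$ we have $F(\beta,N)=F_0+8\pi\aN N^2+O(N^{1/3})$.
\end{corollary}

Our second theorem concerns the condensed phase. By $|z\rangle=\exp(za_0^*-\bar za_0)|\mathrm{vac}\rangle$ we denote the coherent states of the mode $p=0$.

\begin{theorem}\label{thm:second}
Let $v$ be as in Theorem~\ref{thm:main} and fix $\kappa>1$.
\begin{enumerate}[(a)]
\item The Gibbs state satisfies $\int_{\mathbb C}\big|\Tr[|z\rangle\langle z|\,G]-g^{\BEC}(z)\big|\de z\lesssim N^{-1/6}$.
\item The canonical free energy satisfies
\begin{equation}
F^{\mathrm c}(\beta,N)=F_0^++4\pi\aN(2N^2-N_0^2)+F^{\Bog}+F^{\log}+O(N^{1/3}).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
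\begin{enumerate}[(a)]
\item Theorem~\ref{thm:main} proves the conjecture in \cite[Remark~1.4(i)]{BDS}. Theorem~\ref{thm:second} answers the questions in parts (c) and (j) of the same remark for $\kappa>1$.
\item For $\kappa>1$ we have $-F^{\log}\sim N^{1/3}\ln N$. This is therefore the exact order of the remainder in the formula of \cite{BDS,CD}. The new term is the second order contribution of the vertex with one condensed and three excited particles. It has the same origin as the logarithmic mass renormalization in $\Phi^4_3$ theory and as the logarithm in the predictions of \cite{HBBL,AMT} for the critical temperature.
\item Second order perturbation theory \cite{HYL} suggests that a term of the order $N^{1/3}$ is present. We do not compute it. We also do not treat $\kappa\to\infty$ or the thermodynamic limit, where the analogue of $F^{\Bog}$ suggested by \cite{NRS} remains open.
\item Our proof uses several known ideas. The domination of reduced density matrices by free paths goes back to Ginibre \cite{Gin}. Related collision estimates, including a splitting of the time interval, appear in \cite{SU,NNSS}. Coherent state integrals with a small field expansion were developed for lattice bosons in \cite{BFKT}. Our stability estimate for the classical integral follows the ideas of Nelson \cite{Nel} and of Barashkov and Gubinelli \cite{BG}.
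\end{enumerate}
\end{remark}

\subsection{Organization of the article}

Section~\ref{sec:apriori} contains a priori bounds for the Gibbs state. In Section~\ref{sec:reduction} we reduce the partition function to a classical integral, which is evaluated in Section~\ref{sec:classical}. The main results are proved in Section~\ref{sec:proof}. The estimates for the second and third term of the Mayer expansion are given in Appendices~\ref{app:two} and~\ref{app:three}.

\section{A priori bounds for the Gibbs state}\label{sec:apriori}

We introduce the momentum cutoff $M=N^{1/3+\eta}$. For $X=(x_1,\dots,x_k)$ we write $a_X=a_{x_1}\cdots a_{x_k}$. The goal of this section is the following proposition.

\begin{proposition}\label{prop:apriori}
Assume that $|\mu-\mu_0|\le C_1$ and $Z(\mu)\ge e^{-C_1\beta N}Z^0$ for a constant $C_1$. Then, for all $k\in\mathbb N$,
\begin{equation}\label{eq:apriori}
0\le\gamma_k(X;Y):=\Tr[a_Y^*a_XG_\mu]\lesssim_kN^k,\qquad\sum_{|p|>M}\Tr[a_p^*a_pG_\mu]\lesssim N^{-1/3}.
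\end{equation}
For $n\le N$ the same bounds hold with $G_\mu$ replaced by $\one(\cN=n)e^{-\beta(\cH-\mu\cN)}/Z^*$, where $Z^*=\max_{n\le N}e^{\beta\mu n}Z_n$.
\end{proposition}

\subsection{Preparatory lemmas}

Let $B_i$ be independent Brownian motions with generator $\Delta$ that start at $0$, and let $\omega_i=x_i+B_i$. The Feynman--Kac formula reads
\begin{equation}\label{eq:FK}
(e^{-tH_n}\Psi)(X)=\mathbb E\Big[\prod_{i<j}(1-\phi_{ij})\,\Psi(\omega(t))\Big],\qquad\phi_{ij}=1-e^{-\int_0^tv_N(d(\omega_i,\omega_j))}\in[0,1].
\end{equation}
Two paths \emph{collide} if their distance is at most $R$ at some time. Without a collision, $\phi_{ij}=0$.

\begin{lemma}\label{lem:paths}
\begin{enumerate}[(a)]
\item Let $I$ be a time interval of length $\tau\ge R^2$. The set of $x\in\Lambda$ for which $x+B_1$ and $B_2$ collide during $I$ has volume at most $CR\tau\,\mathsf n(B_1)\mathsf n(B_2)$. Here $\mathsf n(B)\ge1$ depends only on the increments of $B$ in $I$, and $\mathbb E\,\mathsf n(B)^k\le C^kk!$.
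\item A Brownian motion in $\mathbb R^3$ with generator $2\Delta$, started at $x$, visits $\{|y|\le R\}$ before time $\beta$ with probability at most $\bar w(x)=CR|x|^{-1}e^{-|x|/\sqrt{2\beta}}$. We have
\[
\int\bar w\lesssim R\beta,\qquad\int\bar w^2+\int\bar w\,\frac R{|x|}\lesssim R^2\sqrt\beta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $n(B)$ count the successive times in $I$ at which $B$ has moved by $R$ since the previous such time. The set in question is covered by $1+n(B_1)+n(B_2)$ balls of radius $3R$. The waiting times are independent copies of $R^2\tau_1$, where $\tau_1$ is the exit time from the unit ball. Hence $\mathbb P(n(B)\ge k)\le e^{\tau/R^2}(\mathbb Ee^{-\tau_1})^k$, and we can take $\mathsf n=1+R^2n/\tau$.

(b) For $|x|\ge R$ the hitting time $\tau_R$ satisfies $\mathbb Ee^{-\tau_R/\beta}=R|x|^{-1}e^{-(|x|-R)/\sqrt{2\beta}}$.
\end{proof}

The next lemma excludes large particle numbers.

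\begin{lemma}\label{lem:largen}
For every $A>0$ there is $C_A\ge1$ such that $Z_n\le e^{-A\beta n}Z_n^0$ for all $n\ge C_AN$ and large $N$.
\end{lemma}

\begin{proof}
We write $Z_n$ as an integral over starting points $x_i\in[0,1)^3$, permutations $\pi$ and end points $y_i\in x_{\pi(i)}+\mathbb Z^3$. The weight is $\frac1{n!}\prod_i(4\pi\beta)^{-3/2}e^{-|y_i-x_i|^2/4\beta}$, and the integrand is the expectation of $\prod(1-\phi_{ij})$ for independent Brownian bridges.

Call a bridge short if $|y_i-x_i|\le6\sqrt\beta$. The heat kernel at time $\beta$ equals $2^{3/2}e^{-|x|^2/8\beta}$ times the one at time $2\beta$, and $Z_n^0$ decreases in $\beta$. Configurations with fewer than $n/2$ short bridges therefore contribute at most $2^{3n/2}e^{-9n/4}Z_n^0\le e^{-n}Z_n^0$.

Now consider one of the other configurations and fix $\ell\ge2$. Divide $[0,1)^3$ into $O(N)$ cubes of side at most $\sqrt\beta$. If $n\ge C\ell N$, we can form $n/(4\ell)$ disjoint groups, each consisting of $\ell$ short bridges that start in one cube. We drop all interactions except those inside the groups.

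Let $v'=\min\{v,\epsilon\}$. For one group we put
\[
Y=\sum_{i<j}Y_{ij},\qquad Y_{ij}=\int_{\beta/3}^{2\beta/3}v_N'(|\omega_i(t)-\omega_j(t)|)\de t .
\]
In this time interval $\omega_i-\omega_j$ is Gaussian with mean $O(\sqrt\beta)$ and variance $\sim\beta$. Hence $\mathbb EY_{ij}\sim_\epsilon N^{-1}\beta^{-1/2}\sim\beta$. Conditioning on the earlier of the two times gives
\[
\mathbb EY_{ij}^2\lesssim\epsilon N^2\,\mathbb EY_{ij}\int_0^\infty\min\{1,R^3t^{-3/2}\}\de t\lesssim\epsilon\,\mathbb EY_{ij}.
\]
For two different pairs we integrate first over a bridge that occurs in only one of them, and find $\mathbb EY_{ij}Y_{kl}\lesssim\beta^2$. For small fixed $\epsilon$ and large $N$ we conclude that
\[
\mathbb Ee^{-Y}\le1-\mathbb EY+\tfrac12\mathbb EY^2\le e^{-c\ell^2\beta},
\]
with $c>0$ independent of $\ell$. The groups are independent, so these configurations contribute at most $e^{-c\ell\beta n/4}Z_n^0$. It remains to choose $\ell$ large.
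\end{proof}

\subsection{Proof of Proposition~\ref{prop:apriori}}

Let $\lambda=e^{\beta\mu}$. Lemma~\ref{lem:largen} with $A=2C_1+1$ and $\lambda_0^nZ_n^0\le Z^0$ give $\lambda^nZ_n/Z(\mu)\le e^{-\beta n}$ for $n\ge C_AN$. Consequently, $\Tr[\cN^kG_\mu]\lesssim_kN^k$.

\emph{The density matrices.} Let $\hp_t$ be the heat kernel on $\Lambda$ and $\hp_t^x=\hp_t(x-\cdot)$. Dropping the interactions of one particle in \eqref{eq:FK}, we see that
\begin{equation}\label{eq:dom}
D_x:=e^{-t\cH}a(\hp_t^x)-a_xe^{-t\cH}\quad\text{has a nonnegative integral kernel.}
\end{equation}
We use this with $t=\beta$, move $a(\hp_\beta^{x_1})$ through the trace and commute it past $a_Y^*$. The result is
\[
\gamma_k(X;Y)\le\lambda\int\hp_\beta(x_1-x)\gamma_k(x,x_2,\dots,x_k;Y)\de x+\lambda\|\gamma_{k-1}\|_\infty\sum_{j=1}^k\hp_\beta(x_1-y_j),
\]
where $\gamma_0=1$. We iterate this inequality $J=\lceil1/\beta\rceil$ times. Since $\max\{1,\lambda^J\}\lesssim1$, $\hp_{J\beta}\lesssim1$ and $\sum_{l\le J}\hp_{l\beta}\lesssim\beta^{-3/2}\lesssim N$, we obtain
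\[
\gamma_k\lesssim_k\int\gamma_k\de x_1+N\|\gamma_{k-1}\|_\infty .
\]
By symmetry the same bound holds in each of the $2k$ variables. The integral of $\gamma_k$ over all of them is $\Tr[a_0^{*k}a_0^kG_\mu]\lesssim_kN^k$. The first bound in \eqref{eq:apriori} follows by induction.

\emph{High momenta.} Let $t=\beta/4$ in \eqref{eq:dom} and $\Pi=e^{-t\cH}\lambda^{\cN/2}$. We first note that
\begin{equation}\label{eq:half}
\Tr\big[a_Y^*e^{-2t\cH}a_X\Pi^2\big]\le\lambda^kZ(\mu)\Tr\Big[\prod_{i=1}^ka(\hp_{\beta/2}^{x_i})\,a_Y^*G_\mu\Big]\lesssim_kN^kZ(\mu).
\end{equation}
The first step is the domination \eqref{eq:dom} at time $\beta/2$. The second follows by normal ordering, because $\hp_{\beta/2}\lesssim N$.

With $\widehat D_p=\int e^{-\mathrm ipx}D_x\de x$ we have $a_pe^{-t\cH}=e^{-tp^2}e^{-t\cH}a_p-\widehat D_p$. Moreover, $Z(\mu)\Tr[a_p^*a_pG_\mu]=\|a_pe^{-t\cH}\Pi\|_{\mathrm{HS}}^2$. By \eqref{eq:half} and Parseval's identity,
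\begin{equation}\label{eq:high}
\sum_{|p|>M}\Tr[a_p^*a_pG_\mu]\lesssim N\sum_{|p|>M}e^{-2tp^2}+\frac1{Z(\mu)}\int\Tr[D_x^*D_x\Pi^2]\de x .
\end{equation}
The first term is $O(N^{-\infty})$.

On the $n$-particle sector, $\int D_x^*D_x\de x$ is $n$ times an integral over paths on $[-t,t]$. In it the paths $2,\dots,n$ interact fully, and path $1$ contributes
\[
\Big(1-\prod_j(1-\phi_{1j}^-)\Big)\Big(1-\prod_j(1-\phi_{1j}^+)\Big)\le\sum_{j,l\ge2}\phi_{1j}^-\phi_{1l}^+ .
\]
The signs refer to the intervals $[-t,0]$ and $[0,t]$. We drop all other interactions of the paths $j$ and $l$ and separate the cases $j=l$ and $j\ne l$. In the sense of kernels this gives
\[
\int D_x^*D_x\de x\le\sum_{k=2,3}\int\mathcal K_k(Y,X)\,a_Y^*e^{-2t\cH}a_X\de X\de Y,
\]
where $\mathcal K_2$ and $\mathcal K_3$ are the kernels of two and three free paths with the weights $\phi_{12}^-\phi_{12}^+$ and $\phi_{12}^-\phi_{13}^+$. Given the positions at time $0$, the two halves of the paths are independent. Lemma~\ref{lem:paths}(b), summed over periodic images, therefore shows $\int\mathcal K_2\lesssim R^2\sqrt\beta$ and $\int\mathcal K_3\lesssim(R\beta)^2$. By \eqref{eq:half}, the last term in \eqref{eq:high} is bounded by a constant times $N^2R^2\sqrt\beta+N^3R^2\beta^2\lesssim N^{-1/3}$.

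\emph{Fixed particle number.} If the traces are restricted to the $n$-particle sector, each use of cyclicity above only lowers $n$. For $n\le N$ the moment bound can be replaced by $n^k\lambda^nZ_n\le N^kZ^*$. The same proof then yields the last statement. \qed

\section{Reduction to a classical integral}\label{sec:reduction}

\subsection{Coherent states and small fields}

Let $\chi:\mathbb R^3\to[0,1]$ be smooth and radial, with $\chi(p)=1$ for $|p|\le1$ and $\chi(p)=0$ for $|p|\ge2$. Put $\chi_p=\chi(p/M)$. From now on $u(x)=\sum_{\chi_p>0}u_pe^{\mathrm ipx}$. Under the measure $\bP_\chi$, the $u_p$ are independent centered complex Gaussians with variances $\lambda_0\chi_p$. With $e(u)=\bigoplus_nu^{\otimes n}/\sqrt{n!}$ we define
\begin{equation}
\Xi_s(u)=\langle e(u),e^{-\beta\cH+s\cN}e(u)\rangle,\qquad\cD=\big\{u:\|u\|_\infty^2\le N^{1+4\eta}\big\}.
\end{equation}
For real $s$ we have $\Xi_s\ge0$.

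\begin{proposition}\label{prop:reduction}
Let $\beta\mu=\beta\mu_0+s$. Then $\int_{\cD}\Xi_s\de\bP_\chi\le Z(\mu)$. Under the assumptions of Proposition~\ref{prop:apriori},
\begin{equation}
\int_{\cD}\Xi_s\de\bP_\chi=Z(\mu)\big(1+O(N^{-1/3})\big),\qquad\int_{\cD^{\mathrm c}}\Xi_s\de\bP_\chi=Z(\mu)\,O(N^{-\infty}).
\end{equation}
\end{proposition}

\begin{proof}
Let $\Upsilon=\prod_p\chi_p^{a_p^*a_p}$. Wick's theorem gives $\int|e(u)\rangle\langle e(u)|\de\bP_\chi=\lambda_0^{\cN}\Upsilon$, and hence
\begin{equation}\label{eq:Ups}
\int\Xi_s\de\bP_\chi=Z(\mu)\Tr[\Upsilon G_\mu],\qquad1-\sum_{|p|>M}a_p^*a_p\le\Upsilon\le1 .
\end{equation}
In view of \eqref{eq:apriori}, it remains to bound the integral over $\cD^{\mathrm c}$.

The function $f=\sum_p\chi(p/2M)e^{\mathrm ip(\cdot-x)}$ satisfies $\|f\|_1\lesssim1$, $\|f\|_2^2\lesssim M^3$ and $a(f)e(u)=u(x)e(u)$. Using $\Upsilon\le1$, $\lambda_0\le1$, normal ordering and \eqref{eq:apriori}, we find
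\[
\int|u(x)|^{2k}\,\Xi_s\de\bP_\chi\le Z(\mu)\Tr[a(f)^ka^*(f)^kG_\mu]\lesssim_kM^{3k}Z(\mu).
\]
By Bernstein's inequality, $\|u\|_\infty^{2k}\lesssim_kM^3\|u\|_{2k}^{2k}$. The integral over $\cD^{\mathrm c}$ is thus bounded by $C_kM^3N^{-k\eta}Z(\mu)$ for every $k$.
\end{proof}

\subsection{The Mayer expansion}

We write $u_t=e^{t\Delta}u$, $t'=\beta-t$, $e_p=e^{-\beta p^2}$, and $\av$ for the average over $t\in[0,\beta]$. Let
\begin{equation}
\cM(u)=\sum_pe_p|u_p|^2,\qquad q(u)=\av\int_\Lambda\overline{u_t}^{\,2}u_{t'}^2\de x,\qquad g=4\pi\aN\beta\sim N^{-5/3}.
\end{equation}

\begin{proposition}\label{prop:mayer}
For $u\in\cD$ and $\Re s\le1$ we have $\Xi_s(u)=\exp\sum_{j\ge1}e^{js}K_j(u)$. The $K_j$ are real homogeneous polynomials of degree $2j$ in $u,\bar u$, and
\begin{equation}\label{eq:Kj}
K_1=\cM,\qquad|K_j(u)|\le C^j\|u\|_\infty^{2j}(R\beta)^{j-1}.
\end{equation}
Moreover, $K_2=-gq+K_2'$ with $K_2'(u)=\tO(N^{-7/3}\|u\|_\infty^4)$.
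\end{proposition}

\begin{proof}
By \eqref{eq:FK}, $\Xi_s$ is the grand canonical partition function of a gas of paths on $[0,\beta]$. Its Mayer functions are $-\phi_{ij}$ and its activity is $e^s\,\overline{u(\omega(0))}\,u(\omega(\beta))$. The claimed formula therefore holds as a formal power series in $e^s$, with
\begin{equation}\label{eq:Kdef}
K_j=\frac1{j!}\int_{\Lambda^j}\mathbb E\Big[\prod_{i=1}^j\overline{u(x_i)}\,u(\omega_i(\beta))\sum_{\mathsf G}\prod_{\{i,l\}\in\mathsf G}(-\phi_{il})\Big]\de X .
\end{equation}
The sum runs over the connected graphs on $\{1,\dots,j\}$. Since $0\le\phi_{il}\le1$, Penrose's inequality \cite{Pen} bounds its modulus by the sum of $\prod\phi_{il}$ over all trees.

For a tree with degrees $d_i$, we integrate over the starting points leaf by leaf. Lemma~\ref{lem:paths}(a) gives the bound
\[
(CR\beta)^{j-1}\prod_i\mathbb E\,\mathsf n(B_i)^{d_i}\le C^j(R\beta)^{j-1}\prod_id_i!\,.
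\]
There are $(j-2)!/\prod(d_i-1)!$ trees with these degrees and at most $4^j$ degree sequences, and $\prod d_i\le2^j$. This proves \eqref{eq:Kj}. On $\cD$ we have $\|u\|_\infty^2R\beta\preceq N^{-2/3}$, so the series converges. The bound for $K_2'$ is proved in Appendix~\ref{app:two}.
\end{proof}

\section{Analysis of the classical integral}\label{sec:classical}

\subsection{The reference measure}

All our integrands are invariant under $u\mapsto e^{\mathrm i\theta}u$. We may therefore write $u=\sqrt r+\psi$ with $r\ge0$ and $\int\psi=0$. Then
\begin{equation}\label{eq:free}
e^{\cM}\de\bP_\chi=Z_+\lambda_0^{-1}e^{-r/N_0}\de r\de\bP_0(\psi),\qquad Z_+=\prod_{p\ne0}(1-\lambda_0\chi_pe_p)^{-1}.
\end{equation}
Under $\bP_0$, the $\psi_p$ are independent centered complex Gaussians with variances
\begin{equation}
C_p=\frac{\lambda_0\chi_p}{1-\lambda_0\chi_pe_p}\le\frac1{1-e_p}\le1+\frac T{p^2}.
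\end{equation}
We put $N_+=\sum_{p\neq0}e_pC_p$. Up to $O(N^{-\infty})$ we have $N_+=N-N_0$ and $\ln Z_+=-\beta F_0^++\beta\mu_0N_+$.

\emph{The condensate.} Let $\varrho(r)=g^{\BEC}(\sqrt r)$. This is a Gaussian density restricted to $(0,\infty)$, with mean $N_0$. It is log-concave, so its moments satisfy $\|r\|_k\lesssim_kN_0$ and $\|r-N_0\|_k\lesssim_k(\Var r)^{1/2}$. Moreover,
\begin{equation}\label{eq:var}
\min\{N_0^2,g^{-1}\}\lesssim\Var r\le(2g)^{-1}.
\end{equation}
The upper bound is the Brascamp--Lieb inequality. For the lower bound, note that $\varrho\lesssim\sqrt g$ if $\mu^{\BEC}\ge0$. Otherwise $\varrho$ is decreasing, which implies $\int r^2\varrho\ge\frac43N_0^2$.

Let $m=N_0^{-1}\int r^2\varrho$. An integration by parts, the moment bounds and \eqref{eq:var} show
\begin{equation}\label{eq:m}
\beta\mu^{\BEC}=2gm-\frac1{N_0},\qquad0\le m-N_0=\frac{\Var r}{N_0}\lesssim\min\Big\{N_0,\frac1{gN_0}\Big\}\le g^{-1/2}.
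\end{equation}
Our reference value of the chemical potential is
\begin{equation}
\mu_*=\mu_0+Ts_*,\qquad s_*=4gN_++2gm\lesssim\beta .
\end{equation}

\emph{The excitations.} Colons denote Wick ordering with respect to $\bP_0$. With $b_p=(1-e_p^2)/(2\beta p^2)$ we define
\begin{gather*}
\cA=\cM(\psi)-N_+,\qquad\cB=\Re\sum_{p\ne0}b_p\psi_p\psi_{-p},\qquad\cC=\Re\av\int\overline{\psi_t}\,\psi_{t'}^2,\\
\cQ={:}q(\psi){:}=q(\psi)-4N_+\cA-2N_+^2 .
\end{gather*}
Expanding $q(\sqrt r+\psi)$ gives
\begin{equation}\label{eq:q}
q(u)=r^2+4r(N_++\cA)+2r\cB+4\sqrt r\,\cC+\cQ+4N_+\cA+2N_+^2 .
\end{equation}
It follows that $gq-s_*\cM=U-gm^2+2gN_+^2-s_*N_+$, where
\begin{equation}\label{eq:U}
U=g\av\int{:}(\overline{u_t}u_{t'}-m)^2{:}=g(r-m)^2+U_\rB+W,\qquad U_\rB=2gN_0(\cA+\cB).
\end{equation}
The perturbation $W=W_{\mathrm e}+W_{\mathrm o}$ has a part that is even in $\psi$ and a part that is odd:
\begin{equation}
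W_{\mathrm e}=g\big[(4r-2m-2N_0)\cA+2(r-N_0)\cB+\cQ\big],\qquad W_{\mathrm o}=4g\sqrt r\,\cC .
\end{equation}
We define the Bogoliubov measure, the reference measure and the reference partition function by
\begin{equation}\label{eq:ref}
\mathrm d\bP_\rB=\frac{e^{-U_\rB}\de\bP_0}{\bE_0e^{-U_\rB}},\qquad\mathrm d\bP=\varrho(r)\de r\de\bP_\rB,\qquad\Zr=\frac{Z_+}{\lambda_0}\,e^{s_*N_+-2gN_+^2}\,Z^{\BEC}\,\bE_0e^{-U_\rB}.
\end{equation}

Let $s=s_*+y$ with $|s|\le1$, and $\xi=r-N_0+\cA$. Proposition~\ref{prop:mayer}, \eqref{eq:free}, \eqref{eq:m} and \eqref{eq:U} show that on $\cD$
\begin{equation}\label{eq:Y}
\Xi_s\de\bP_\chi=\Zr\,e^{yN}e^{Y}\de\bP,\qquad Y=-W+y\xi+\cR_s+\tO(N^{-1}),
\end{equation}
where
\begin{equation}
\cR_s=(e^s-1-s)\cM-(e^{2s}-1)gq+e^{2s}K_2'+e^{3s}K_3 .
\end{equation}
We put $\sigma^2=\bE\xi^2$. The main result of this section is the following.

\begin{proposition}\label{prop:classical}
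We have $\sigma\gtrsim N^{1/2}$. For $y=0$,
\begin{equation}\label{eq:cl1}
\int_{\cD}e^Y\de\bP=1-\beta F^{\log}+O(N^{-1/3}).
\end{equation}
There is a constant $C$ such that, for every $\ell>0$, $|y|\le\ell N^{-1/6}/\sigma$ and $N\ge N(\ell)$,
\begin{equation}\label{eq:cl2}
\int_{\cD}e^Y\de\bP\ge1-\beta F^{\log}+\tfrac12y^2\sigma^2-C(1+\ell)N^{-1/3}.
\end{equation}
\end{proposition}

\subsection{Gaussian computations}

\begin{lemma}\label{lem:bog}
We have $\ln\bE_0e^{-U_\rB}=-\beta F^{\Bog}+O(N^{-1/3})$, $\bE_0e^{-U_\rB}\ge1$ and $\bE_0e^{-2U_\rB}\lesssim1$. The measure $\bP_\rB$ is centered, Gaussian and translation invariant, with $\bE_\rB|\psi_p|^2\sim C_p$ and
\begin{equation}\label{eq:cov}
\sum_{p\neq0}\Big(\big|\bE_\rB|\psi_p|^2-C_p\big|+\big|\bE_\rB\psi_p\psi_{-p}\big|\Big)\lesssim\frac{TN_0}N .
\end{equation}
\end{lemma}

\begin{proof}
For each pair $\{p,-p\}$, the variables $(\psi_p\pm\overline{\psi_{-p}})/\sqrt2$ diagonalize $U_\rB$. Let $x_\pm=2gN_0C_p(e_p\pm b_p)$ and $\Phi(x)=x-\ln(1+x)$. Under $\bP_\rB$ these variables have the variances $C_p/(1+x_\pm)$, and
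\[
\ln\bE_0e^{-\theta U_\rB}=\frac12\sum_{p\ne0}\big[\Phi(\theta x_+)+\Phi(\theta x_-)\big],\qquad\theta=1,2 .
\]
Let $x_0=16\pi\aN N_0/p^2\lesssim N_0/(Np^2)$. We have $C_pb_p\le T/p^2$ and $e_p/b_p=\beta p^2/\sinh(\beta p^2)$. If $\beta p^2\le1$, we also have $C_p^{-1}=N_0^{-1}+1-e_p$. These facts imply
\[
0\le x_+\le x_0,\qquad x_0-x_+\lesssim x_0\Big(\min\{1,\beta p^2\}+\frac T{N_0p^2}\Big),\qquad|x_-|\le x_0\min\{1,\beta p^2\}\lesssim\beta .
\]
Since $|\Phi'(x)|\lesssim|x|$ for $x\ge-1/2$, replacing $\Phi(x_+)+\Phi(x_-)$ by $\Phi(x_0)$ changes the sum by at most $C(N_0/N)^2(\sqrt\beta+T/N_0)\lesssim N^{-1/3}$. The left side of \eqref{eq:cov} is bounded by $C\sum C_px_0\lesssim(T+M)N_0/N$. The remaining claims follow from $\Phi\ge0$ and $\sum x_0^2\lesssim1$.
\end{proof}

We use Gaussian hypercontractivity \cite[Chapters 5 and 6]{Jan}. A polynomial $P$ of degree at most four in Gaussian variables satisfies $\|P\|_k\lesssim_k\|P\|_2$, and $|P|>t\|P\|_2$ has probability at most $Ce^{-c\sqrt t}$. By Lemma~\ref{lem:bog} and the Cauchy--Schwarz inequality, we also have $\|P\|_{L^k(\bP_\rB)}\lesssim_k\|P\|_{L^2(\bP_0)}$.

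\begin{lemma}\label{lem:moments}
In $L^2(\bP_0)$ we have
\begin{equation}\label{eq:norms}
\|\cA\|+\|\cB\|\lesssim T,\qquad\|\cC\|^2\lesssim T^3\ln N,\qquad\|\cQ\|\lesssim T^{9/4}.
\end{equation}
Under $\bP$,
\begin{equation}\label{eq:W}
\begin{gathered}
\|W_{\mathrm e}\|_k\lesssim_kN^{-1/6},\qquad\|W_{\mathrm o}\|_k\lesssim_kN^{-1/6}\sqrt{\ln N},\\
|\bE W|\lesssim N^{-1/3},\qquad\tfrac12\bE W^2=-\beta F^{\log}+O(N^{-1/3}).
\end{gathered}
\end{equation}
The bounds \eqref{eq:W} remain true if $r$ is fixed at the value $N_0$.
\end{lemma}

\begin{proof}
The bounds for $\cA$ and $\cB$ follow from $e_pC_p\le b_pC_p\le T/p^2$. Let $\Gamma_\tau(x)=\sum_{p\neq0}C_pe^{-\tau p^2}e^{\mathrm ipx}$. Contractions inside $\cC$ vanish because $\int\psi=0$. Wick's theorem thus gives
\[
\bE_0\cC^2=\Big\langle\int\Gamma_\tau\Gamma_{2\beta-\tau}^2\Big\rangle,\qquad\bE_0\cQ^2=4\Big\langle\int\Gamma_\tau^2\Gamma_{2\beta-\tau}^2\Big\rangle .
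\]
The brackets denote the average over $\tau\in[0,2\beta]$ with density $\hat\tau/\beta^2$, where $\hat\tau=\min\{\tau,2\beta-\tau\}$. Note that $\langle(\beta/\hat\tau)^{3/2}\rangle\lesssim1$.

We write $\Gamma_\tau=\Gamma+\Gamma'_\tau$, where $\Gamma$ has the Fourier coefficients $e_p/(\beta p^2+N_0^{-1})$ for $p\ne0$. Distinguishing $\beta p^2\le1$ and $\beta p^2>1$, we see that the coefficients of $\Gamma_\tau'$ are $O(e^{-\tau p^2/2})$. The Hausdorff--Young inequality yields
\[
\|\Gamma\|_2\lesssim T,\quad\|\Gamma\|_4\lesssim T^{9/8},\quad\|\Gamma\|_\infty\lesssim T^{3/2},\quad\|\Gamma'_\tau\|_2\lesssim\tau^{-3/4},\quad\|\Gamma'_\tau\|_\infty\lesssim\tau^{-3/2}.
\]
In particular, $\|\Gamma'_\tau\|_4\lesssim T^{9/8}$ for $\tau\ge\beta$. One of the times $\tau$ and $2\beta-\tau$ is at least $\beta$, so H\"older's inequality shows
\[
\|\Gamma_\tau\Gamma_{2\beta-\tau}\|_2\lesssim T^{9/4}(\beta/\hat\tau)^{3/4},\qquad\Big|\int\Gamma_\tau\Gamma_{2\beta-\tau}^2-\int\Gamma^3\Big|\lesssim T^3(\beta/\hat\tau)^{3/2}.
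\]
This proves the bound for $\cQ$ and $\bE_0\cC^2=\int\Gamma^3+O(T^3)$.

Let $\Gamma^\infty$ be the function $\Gamma$ with $N_0^{-1}$ replaced by $0$. For $x\in[-\frac12,\frac12]^3$,
\[
\Gamma^\infty(x)=T\int_\beta^\infty(\hp_t(x)-1)\de t=\frac T{4\pi|x|}\operatorname{erf}\Big(\frac{|x|}{2\sqrt\beta}\Big)+O(T).
\]
Hence
\[
\int(\Gamma^\infty)^3=\frac{T^3}{(4\pi)^2}\ln\beta^{-1/2}+O(T^3)=\frac{T^3\ln N}{48\pi^2}+O(T^3).
\]
A comparison of Fourier coefficients gives $0\le\int\Gamma^3\le\int(\Gamma^\infty)^3$, which completes the proof of \eqref{eq:norms}. If $N_0\ge T$, then $\|\Gamma-\Gamma^\infty\|_\infty\lesssim T$ and the two integrals differ by $O(T^3)$. If $N_0<T$, then $N_0\ln N\le N$.

By \eqref{eq:cov}, passing from $\bP_0$ to $\bP_\rB$ changes each covariance by $O(T)$ in the supremum norm. This changes the expectation of $\cC^2$ by at most $CT\langle T^2+\|\Gamma_\tau\|_2^2\rangle\lesssim T^3$. In all cases we find
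\[
\tfrac12\bE W_{\mathrm o}^2=8g^2N_0\bE_\rB\cC^2=8g^2N_0\frac{T^3\ln N}{48\pi^2}+O(g^2NT^3)=-\beta F^{\log}+O(N^{-1/3}).
\]
The norm bounds in \eqref{eq:W} follow from \eqref{eq:var}, \eqref{eq:m} and \eqref{eq:norms}. By parity, $\bE W_{\mathrm o}=\bE W_{\mathrm o}W_{\mathrm e}=0$. Finally, \eqref{eq:cov} gives $|\bE_\rB\cA|\lesssim TN_0/N$ and $|\bE_\rB\cQ|\lesssim T^2$. With \eqref{eq:m} we obtain
\[
\bE W=-2g(m-N_0)\bE_\rB\cA+g\bE_\rB\cQ=O(N^{-1/3}).
\]
Nothing changes if $r=N_0$ is fixed.
\end{proof}

The pointwise bounds in Proposition~\ref{prop:mayer} lose a factor $N^{c\eta}$. The next lemma, proved in Appendices~\ref{app:two} and~\ref{app:three}, removes this loss on average.

\begin{lemma}\label{lem:clusters}
For fixed $r\ge0$ we have $|\bE_\rB K_2'|+|\bE_\rB K_3|\lesssim N^{-1/3}(1+r/N)^3$.
\end{lemma}

\subsection{Stability}

Let $\cG$ be the set of $u\in\cD$ with $g(r-m)^2\le N^\delta$ and
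\begin{equation}\label{eq:good}
|\cA|,|\cB|\le N^\delta T,\qquad|\cC|\le N^\delta T^{3/2},\qquad|\cQ|\le N^\delta T^{9/4}.
\end{equation}
On $\cG$ we have $|W|\lesssim N^{-1/6+2\delta}$. Since $\bE|u(x)|^{2k}\lesssim_kM^{3k}$, the argument in Proposition~\ref{prop:reduction} and our moment bounds show $\bP(\cG^{\mathrm c})=O(N^{-\infty})$. We need the same statement with the weight $e^{-W}$.

\begin{lemma}\label{lem:stability}
We have $\int_{\cD\setminus\cG}e^{-W}\de\bP=O(N^{-\infty})$.
\end{lemma}

\begin{proof}
\emph{Typical fields.} Let $X$ have the law $\bP_0$, and let $P_j$ be a Wick monomial of degree $j$ in $\overline{X_t}(x)$ and $X_{t'}(x)$. Its Fourier coefficients vanish for $|k|>8M$. For $j\ge2$, the Hausdorff--Young inequality and $C_p\lesssim M^2/p^2$ give
\[
\bE_0|\widehat P_j(k)|^2\lesssim\sup_\tau\|\Gamma_\tau\|_j^j\preceq T^2,\ T^3,\ T^{9/2}\qquad(j=2,3,4).
\]
We write $\|P\|_{-1}^2=\sum_{k\ne0}|\widehat P(k)|^2/k^2$. By Markov's inequality there is a closed set $\mathcal T$ with $\bP_0(\mathcal T)\ge1/2$ on which $\|X\|_\infty^2\preceq N$ and, for all these monomials,
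\begin{equation}\label{eq:typical}
\begin{aligned}
\av\Big|\int P_j\Big|&\preceq0,\ T,\ T^{3/2},\ T^{9/4}&&(j=1,2,3,4),\\
\av\|P_j\|_{-1}&\preceq T^{1/2},\ T^{5/4},\ T^{7/4}&&(j=1,2,3).
\end{aligned}
\end{equation}
Let $\cE(h)=\sum|h_p|^2/C_p$ and $\mathsf d(\psi)=\min_{X\in\mathcal T}\cE(\psi-X)$. The Gaussian isoperimetric inequality \cite{Bor} implies $\bP_0(\mathsf d>t)\le e^{-t}$.

\emph{A pointwise bound.} We claim that on $\cD$
\begin{equation}\label{eq:stab}
U\ge N^{-\delta/10}g(r-m)^2-\tfrac12\mathsf d(\psi)-N^{\delta/10}.
\end{equation}
Write $\psi=X+h$ with $X\in\mathcal T$ and $\cE:=\cE(h)=\mathsf d(\psi)$. Let $\varphi=\sqrt r+h=u-X$ and $\cV=g\||\varphi|^2-m\|_2^2$. We have
\[
\|\varphi\|_\infty^2\preceq N,\qquad\|h\|_2^2\le\|\nabla h\|_2^2\preceq T\cE .
\]
We insert $u=\varphi+X$ in \eqref{eq:U} and use the binomial formula for Wick products.

The term without $X$ is $g\av\int(\overline{\varphi_t}\varphi_{t'}-m)^2$. Since $\|\varphi_t-\varphi\|_2^2\le\beta\|\nabla h\|_2^2\preceq\cE$, we have $g\|\overline{\varphi_t}\varphi_{t'}-|\varphi|^2\|_2^2\preceq\beta\cE$. This term is therefore at least $\frac12\cV-\tO(\beta\cE)$.

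Every other term has the form $g\av\int P_jF_j$, where $F_j$ is a polynomial in $\overline{\varphi_t}$, $\varphi_{t'}$ and $m$. It satisfies
\[
\|F_j\|_\infty\preceq N^{(4-j)/2},\qquad\|\nabla F_j\|_2\preceq N^{(3-j)/2}(T\cE)^{1/2},
\]
and $F_4$ is constant. We use $|\int P_jF_j|\le|\int P_j|\,\|F_j\|_\infty+\|P_j\|_{-1}\|\nabla F_j\|_2$ and \eqref{eq:typical}. For $j=1,2$ the term is $\tO(1+\cE^{1/2})$, and for $j=3,4$ it is smaller by a factor $N^{-1/6}$. Hence
\[
U\ge\tfrac12\cV-\tfrac14\cE-N^{\delta/10}.
\]
Moreover, $r-m=\int(|\varphi|^2-m)-\|h\|_2^2$ and $g\|h\|_2^4\preceq gNT\cE\lesssim\cE$. Thus $g(r-m)^2\preceq\cV+\cE$, and \eqref{eq:stab} follows.

\emph{Integration.} The measure $e^{-W}\de\bP$ equals $e^{-U-r/N_0}\de r\de\bP_0$ divided by
\[
\bE_0e^{-U_\rB}\int_0^\infty e^{-r/N_0-g(r-m)^2}\de r\gtrsim1 .
\]
For the last bound we restricted to $r\in[m,m+1]$ and used $m\lesssim N_0$, $N_0\gtrsim1$. On $\cD$ we have $r\le N^2$. By hypercontractivity, \eqref{eq:good} fails with $\bP_0$-probability at most $\exp(-N^{\delta/3})$. Now \eqref{eq:stab} and H\"older's inequality give
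\[
\int_{\cD\setminus\cG}e^{-W}\de\bP\lesssim N^2e^{N^{\delta/10}}\Big[e^{-N^{9\delta/10}}\bE_0e^{\mathsf d/2}+e^{-N^{\delta/3}/3}\big(\bE_0e^{3\mathsf d/4}\big)^{2/3}\Big]=O(N^{-\infty}).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:classical}}

We have $\sigma^2=\Var r+\bE_\rB\cA^2$ and $\bE_\rB\cA^2\gtrsim\sum e_p^2C_p^2\gtrsim N$. By \eqref{eq:var} we also have $\sigma\gtrsim\min\{N_0,N^{5/6}\}$. Consequently,
\begin{equation}\label{eq:xi}
|\bE\xi|\lesssim TN_0/N\lesssim N^{-1/6}\sigma,\qquad\|\xi\|_k\lesssim_k\sigma,\qquad|s|\lesssim(1+\ell)N^{-2/3}.
\end{equation}
On $\cD$, Proposition~\ref{prop:mayer} shows $\cR_s=\tO(N^{-1/3})$ for fixed $\ell$. From \eqref{eq:q} we get $|\bE q|\lesssim N^2$, and the first term in $\cR_s$ is nonnegative. Lemma~\ref{lem:clusters} therefore implies
\begin{equation}\label{eq:R}
\bE\cR_s\ge-C(1+\ell)N^{-1/3},\qquad|\bE\cR_{s_*}|\lesssim N^{-1/3}.
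\end{equation}
The moments of $W$, $\xi$ and $\cR_s$ grow at most polynomially in $N$. In expectations of their products, a factor $\one_\cG$ can thus be dropped at the cost $O(N^{-\infty})$. By \eqref{eq:W} and \eqref{eq:xi}, $\bE[\one_\cG|Y|^3]=o(N^{-1/3})$ and
\begin{equation}\label{eq:taylor}
\bE\big[\one_\cG(1+Y+\tfrac12Y^2)\big]=1-\bE W+y\bE\xi+\bE\cR_s+\tfrac12\bE(W-y\xi)^2+o(N^{-1/3}).
\end{equation}
By parity, $|y\bE W\xi|=|y\bE W_{\mathrm e}\xi|\lesssim\ell N^{-1/3}$. The inequality $e^Y\ge1+Y+Y^2/2+Y^3/6$ now proves \eqref{eq:cl2}.

If $y=0$, then $|Y|\le1$ on $\cG$, so that $e^Y=1+Y+Y^2/2+O(|Y|^3)$ there. The set $\cD\setminus\cG$ is negligible by Lemma~\ref{lem:stability}. Together with \eqref{eq:W}, \eqref{eq:R} and \eqref{eq:taylor}, this proves \eqref{eq:cl1}. \qed

\section{Proof of the main results}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor}}

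We first compute $F_{\mathrm{ref}}=\mu_*N-T\ln\Zr$. Let
\begin{align*}
X_1&=F^{\BEC}-8\pi\aN N_0^2+T(1+\ln N_0),\\
X_2&=F_0^{\BEC}+T(1+\ln N_0)=T\big[1-(N_0+1)\ln(1+N_0^{-1})\big].
\end{align*}
In \eqref{eq:ref} we insert $\ln Z^{\BEC}=-\beta F^{\BEC}+(s_*-4gN_+-N_0^{-1})N_0$ and use Lemma~\ref{lem:bog}. Since $2N_+^2+4N_+N_0=2(N^2-N_0^2)+O(N^{-\infty})$, we find
\begin{equation}\label{eq:Fref}
F_{\mathrm{ref}}=F_0^++8\pi\aN N^2-T(1+\ln N_0)+X_1+X_2+F^{\Bog}+O(N^{1/3}).
\end{equation}

By the Gibbs variational principle, $F^{\BEC}$ is the minimum of $\int(4\pi\aN r^2+T\ln\tilde\varrho)\tilde\varrho\de r$ over probability densities $\tilde\varrho$ on $(0,\infty)$ with mean $N_0$. Among these, the exponential density has the largest entropy, namely $1+\ln N_0$, and its second moment is $2N_0^2$. Hence $-4\pi\aN N_0^2\le X_1\le0$. We also have $-T/N_0\le X_2\le0$. It follows that
\[
|X_1+X_2-\min\{X_1,X_2\}|\lesssim\min\{N_0^2/N,\,T/N_0\}\lesssim N^{1/9}.
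\]
Thus $F_{\mathrm{ref}}$ equals the sum of the first four terms in \eqref{eq:main}, up to $O(N^{1/3})$.

Next, let $P(y)=\ln Z(\mu_*+Ty)-yN$ and $y_1=\ell N^{-1/6}/\sigma$. The function $P$ is convex, and it is finite on $[-y_1,y_1]$ by Lemma~\ref{lem:largen}. Note that $|\beta F^{\log}|\lesssim N^{-1/3}\ln N$. The first statement of Proposition~\ref{prop:reduction}, \eqref{eq:Y} and \eqref{eq:cl2} give
\begin{equation}\label{eq:P1}
P(y)\ge\ln\Zr-\beta F^{\log}+\tfrac12y^2\sigma^2-C(1+\ell)N^{-1/3},\qquad|y|\le y_1 .
\end{equation}
By \eqref{eq:Fref} we have $F_{\mathrm{ref}}\le F_0+CN$. Together with \eqref{eq:P1} and $0\le\mu_*-\mu_0\lesssim1$, this shows that $\mu_*$ satisfies the assumptions of Proposition~\ref{prop:apriori}. Proposition~\ref{prop:reduction} and \eqref{eq:cl1} now yield
\begin{equation}\label{eq:P2}
P(0)=\ln\Zr-\beta F^{\log}+O(N^{-1/3}).
\end{equation}

We fix $\ell$ so large that \eqref{eq:P1} and \eqref{eq:P2} imply $P(\pm y_1)>P(0)$. Then $P$ attains its minimum at some $y\in(-y_1,y_1)$. There $P'(y)=0$, which means that $\mu_*+Ty$ is the true chemical potential. Hence $F(\beta,N)=\mu_*N-TP(y)$. By \eqref{eq:P1} and \eqref{eq:P2}, $P(y)=P(0)+O(N^{-1/3})$. We conclude that
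\[
F(\beta,N)=F_{\mathrm{ref}}+F^{\log}+O(N^{1/3}),
\]
which proves Theorem~\ref{thm:main}.

If $\kappa<1$, then $X_1$, $F^{\Bog}$ and $F^{\log}$ are $O(1)$. If $\kappa>1$, then $X_2=O(1)$ and $gN_0^2\sim N^{1/3}$. In this case the restriction of the Gaussian $\varrho$ to $r>0$ is immaterial, so that up to $O(N^{-\infty})$
\begin{equation}\label{eq:gauss}
\varrho(r)=\sqrt{g/\pi}\,e^{-g(r-N_0)^2},\qquad F^{\BEC}=4\pi\aN N_0^2+\tfrac T2\ln(g/\pi);
\end{equation}
compare \cite[Proposition~1.2]{BDS}. Since $g/\pi=4\beta\aN$, Corollary~\ref{cor} follows from \eqref{eq:Fref}. \qed

\subsection{Proof of Theorem~\ref{thm:second}}

\emph{Part (a).} Let $\mu=\mu_*+Ty$ be the true chemical potential. We have just shown that $|y|\sigma\lesssim N^{-1/6}$ and $Z(\mu)\le\Zr e^{yN}(1+\tO(N^{-1/3}))$. The probability density $f(z)=\Tr[|z\rangle\langle z|G]$ is radial.

We integrate $\Xi_s\de\bP_\chi$ over the nonzero modes and put $u_0=\sqrt{\lambda_0}\,z$. As in \eqref{eq:Ups}, the result is
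\[
Z(\mu)\Tr[|z\rangle\langle z|\Upsilon G]\de z\le Z(\mu)f(z)\de z .
\]
Let $f_1$ be the density of $r=\lambda_0|z|^2$ under $f$. By \eqref{eq:Y},
\[
f_1(r)\ge\big(1-\tO(N^{-1/3})\big)\varrho(r)\,\bE_\rB[\one_\cG e^Y].
\]
We use $e^Y\ge1+Y$ and $\bE_\rB W_{\mathrm o}=0$, and obtain
\[
\|f_1-\varrho\|_1=2\int[\varrho-f_1]_+\lesssim\bE|W_{\mathrm e}|+|y|\sigma+\tO(N^{-1/3})\lesssim N^{-1/6}.
\]
Since $1-\lambda_0\lesssim1/N$, the dilation by $\lambda_0$ changes $\varrho$ by $O(N^{-5/6})$ in $L^1$. This proves (a).

\emph{Part (b).} We take $y=0$. Let $\pi_u(n)$ be the fraction of $\Xi_{s_*}(u)$ that comes from the $n$-particle sector. This is a probability distribution in $n$. We apply \eqref{eq:Ups} in one sector and use the last statement of Proposition~\ref{prop:apriori}. The complement of $\cG$ is negligible by Proposition~\ref{prop:reduction} and Lemma~\ref{lem:stability}. For $n\le N$ this gives
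\begin{equation}\label{eq:sector}
e^{\beta\mu_*n}Z_n=\Zr\int_\cG\pi_u(n)e^Y\de\bP+O(N^{-1/3}Z^*)+O(N^{-\infty}\Zr).
\end{equation}

Let $u\in\cG$, so that $\cM\sim N$. We put $\Delta=(e^{s_*}-1)\cM+2e^{2s_*}K_2=\tO(N^{1/3})$. For complex $\theta$ with $|\Re\theta|\le\pi$ and $|\operatorname{Im}\theta|\le1/2$, Proposition~\ref{prop:mayer} shows
\[
\sum_n\pi_u(n)e^{\mathrm in\theta}=\exp\Big[(\cM+\Delta)(e^{\mathrm i\theta}-1)+\tO\big(N^{1/3}|\theta|^2+N^{-1/3}|\theta|\big)\Big].
\]
Let $\Poi_x(n)=e^{-x}x^n/n!$. Fourier inversion and the choice $\theta=\pm\mathrm iN^{-1/2}$ give, respectively,
\begin{equation}\label{eq:poi}
\pi_u(n)=\Poi_{\cM+\Delta}(n)+\tO(N^{-7/6}),\qquad\pi_u(n)\lesssim e^{-|n-\cM|/\sqrt N}.
\end{equation}
Recall that $\cM=r+N_++\cA$. For fixed $\psi$, only the interval $I=\{r:|\cM-n|\le N^{1/2+\delta}\}$ matters in \eqref{eq:sector}. We have
\begin{equation}\label{eq:poi2}
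\int_0^\infty\Poi_x(n)\de x=1,\qquad|\partial_x\Poi_x(n)|\lesssim1/x .
\end{equation}
Hence $\int\one_\cG\,\pi_u(n)\de r\lesssim1$. Since $\varrho\lesssim\sqrt g$ and $e^Y\lesssim1$ on $\cG$, \eqref{eq:sector} implies $Z^*\lesssim\sqrt g\,\Zr$.

Now let $n=N$. Up to an error $O(N^{-\infty})$, we may restrict to those $\psi$ that satisfy \eqref{eq:good} and $\|\psi\|_\infty^2\le N^{1+4\eta}/4$. For $r\in I$ we then have $u\in\cG$ and $r-N_0=-\cA+O(N^{1/2+\delta})$.

The functions $\Delta$ and $\cR_{s_*}$ are polynomials of degree at most six in $\sqrt r$. For $r\le2N$ they are $\tO(N^{1/3})$ and $\tO(N^{-1/3})$, respectively. By Markov's inequality for polynomials, their values on $I$ differ from those at $r=N_0$ by $\tO(N^\delta)$ and $\tO(N^{-2/3+\delta})$. With \eqref{eq:poi} and \eqref{eq:poi2} we obtain $\int_I\pi_u(N)\de r=1+O(N^{-2/5})$. For $r\in I$ we also obtain
\[
Y-g(r-N_0)^2=Y'+O(N^{-2/5}),\qquad Y'=(-W+\cR_{s_*})\big|_{r=N_0}+g(3\cA^2+2\cA\cB).
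\]
The last term in $Y'$ is $O(N^{-1/3})$ in every $L^k(\bP_\rB)$. Lemmas~\ref{lem:moments} and~\ref{lem:clusters} apply with $r=N_0$. The Taylor expansion used for \eqref{eq:cl1} therefore shows that the integral of $e^{Y'}$ over our set of $\psi$ is $1-\beta F^{\log}+O(N^{-1/3})$.

Combining this with \eqref{eq:gauss} and \eqref{eq:sector}, we arrive at
\[
e^{\beta\mu_*N}Z_N=\Zr\sqrt{4\beta\aN}\,\big(1-\beta F^{\log}+O(N^{-1/3})\big).
\]
That is, $F^{\mathrm c}=F-\frac T2\ln(4\beta\aN)+O(N^{1/3})$. Part (b) now follows from \eqref{eq:cor}. \qed

\appendix

\section{The two-body cluster}\label{app:two}

We prove the bounds for $K_2'$ in Proposition~\ref{prop:mayer} and Lemma~\ref{lem:clusters}. All constants below depend on $v$ only through $R_0$. We may therefore assume that $v$ is bounded, keeping $\bP_\rB$ fixed. Indeed, for the potentials $\min\{v,k\}$ the coefficients of $K_2$ converge as $k\to\infty$, and so do the scattering lengths \cite[Section~3]{BFS}.

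\emph{Reduction to the relative motion.} By \eqref{eq:Kdef}, $-2K_2$ is the integral over two paths with the weight $\phi_{12}$. We replace $\phi_{12}$ by the sum of the corresponding expressions for the periodic images of $v_N$. This makes a difference only if $B_1-B_2$ has diameter at least $1/2$, and it costs $O(e^{-c/\beta}\|u\|_\infty^4)$. The relative coordinate $x$ then ranges over $\mathbb R^3$, and the center of mass $X\in\Lambda$ moves freely.

On $\mathbb R^3$ let $\mathfrak h_0=-2\Delta$ and $\mathfrak h=\mathfrak h_0+v_N$. We put
\[
\Psi(x)=e^{\beta\Delta_X/4}\big[u(X+x/2)u(X-x/2)\big],\qquad\Psi_t=e^{-t\mathfrak h_0}\Psi,\qquad A(t)=\Psi_t(0).
\]
By Duhamel's formula, $-2K_2$ is, up to the above error, the integral over $X$ of
\begin{equation}\label{eq:A1}
\int_0^\beta\langle v_N\Psi_{\beta-t},e^{-t\mathfrak h}\Psi\rangle\de t .
\end{equation}
The function $\Psi_t$ is even in $x$. Bernstein's inequality therefore gives
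\begin{equation}\label{eq:A2}
|A|\le\|u\|_\infty^2,\qquad|A'|\lesssim M^2\|u\|_\infty^2,\qquad\sup_{|x|\le R}|\Psi_t(x)-A(t)|\lesssim(RM)^2\|u\|_\infty^2 .
\end{equation}

\emph{The scattering length.} Let $1-w$ be the solution of $\mathfrak h(1-w)=0$ that tends to $1$ at infinity. Then $0\le w\le R/|x|$ and $\int v_N(1-w)=8\pi\aN$. We define
\[
w_t=1-e^{-t\mathfrak h}1=\int_0^te^{-s\mathfrak h}v_N\de s=\int_0^te^{-(t-s)\mathfrak h_0}\,v_Ne^{-s\mathfrak h}1\de s .
\]
For $t\le\beta$ we have $0\le w_t\le\bar w$ with $\bar w$ in Lemma~\ref{lem:paths}(b). The nonnegative function $v_Ne^{-t\mathfrak h}1$ has the integral $8\pi\aN+\mathfrak m(t)$, where $\mathfrak m(t)=\langle v_N,e^{-t\mathfrak h}w\rangle\ge0$. Since $-\mathfrak m'(t)=\langle v_N,e^{-t\mathfrak h}v_N\rangle$, the function $\mathfrak m$ is decreasing and convex. Consequently,
\begin{equation}\label{eq:A3}
\int_0^\beta\mathfrak m=\langle w_\beta,w\rangle\lesssim R^2\sqrt\beta,\qquad\mathfrak m(t)+\beta|\mathfrak m'(t)|\lesssim R^2\beta^{-1/2}\quad\text{for }t\ge\beta/2 .
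\end{equation}
Moreover, $\int_0^\beta(8\pi\aN+\mathfrak m)=\int w_\beta\lesssim R\beta$.

In \eqref{eq:A1} we replace $\Psi_{\beta-t}$ by $A(\beta-t)$. By \eqref{eq:A2}, the error is $O((RM)^2R\beta\|u\|_\infty^4)$. The remaining factor $\langle v_N,e^{-t\mathfrak h}\Psi\rangle$ is the derivative of
\[
\langle w_t,\Psi\rangle=\int_0^t\langle v_Ne^{-s\mathfrak h}1,\Psi_{t-s}\rangle\de s=\int_0^t(8\pi\aN+\mathfrak m(s))A(t-s)\de s+O\big((RM)^2R\beta\|u\|_\infty^2\big).
\]
We integrate by parts in $t$ to estimate the contribution of the last error, which costs a factor $1+\beta M^2$. The main term is the derivative at time $\beta$ of the convolution $(8\pi\aN+\mathfrak m)*\overline A*A$. With $E=\int_\Lambda\overline A*A\de X$ we thus have
\begin{equation}\label{eq:A4}
-2K_2=8\pi\aN E(\beta)+\int_0^\beta\mathfrak m(t)E'(\beta-t)\de t+\tO(N^{-3}\|u\|_\infty^4).
\end{equation}
In momentum space, with $k=(p_1-p_2)/2$ and $k'=(p_3-p_4)/2$,
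\[
E(t)=\sum_{p_1+p_2=p_3+p_4=P}e^{-\beta P^2/2}\,\overline{u_{p_1}u_{p_2}}\,u_{p_3}u_{p_4}\,E_{k,k'}(t),\qquad E_{k,k'}(t)=\int_0^te^{-2sk^2-2(t-s)k'^2}\de s .
\]
In particular, $E(\beta)=\beta q(u)$, so the first term in \eqref{eq:A4} equals $2gq$. By \eqref{eq:A2}, $E'=\tO(\|u\|_\infty^4)$. Together with \eqref{eq:A3}, this proves $K_2'=\tO(N^{-7/3}\|u\|_\infty^4)$.

\emph{The expectation.} Let $J_{k,k'}=\int_0^\beta\mathfrak m(t)E_{k,k'}'(\beta-t)\de t$. Since $|E_{k,k'}'|\le1$, we have $|J_{k,k'}|\lesssim R^2\sqrt\beta$. For $k'=\pm k$ we have $E_{k,k}(t)=te^{-2tk^2}$, and we write
\[
J_{k,k}=\mathfrak m(\beta)E_{k,k}(\beta)+\int_0^\beta\big(\mathfrak m(t)-\mathfrak m(\beta)\big)E'_{k,k}(\beta-t)\de t .
\]
For $t\le\beta/2$ we use $|E_{k,k}'(\beta-t)|\lesssim e^{-\beta k^2/2}$. For $t\ge\beta/2$ we use $\mathfrak m(t)-\mathfrak m(\beta)\lesssim R^2\beta^{-3/2}(\beta-t)$. With \eqref{eq:A3} this gives
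\[
|J_{k,k}|\lesssim R^2\sqrt\beta\,(1+\beta k^2)^{-2}.
\]
By Wick's theorem and Lemma~\ref{lem:bog},
\[
\big|\bE_\rB\overline{u_{p_1}u_{p_2}}u_{p_3}u_{p_4}\big|\lesssim(1+n_{p_1})(1+n_{p_2})(\delta_{p_1,p_3}+\delta_{p_1,p_4})+\delta_{P,0}\,n_{p_1}n_{p_3}
\]
for a sequence $n_p\ge0$ with $\sum_pn_p\lesssim N+r$. The sum of $e^{-\beta P^2/2}(1+\beta k^2)^{-2}$ over one of $p_1,p_2$ is $O(N)$, and the sum over both is $O(N^2)$. The middle term in \eqref{eq:A4} therefore has an expectation of size $O(R^2\sqrt\beta\,(N+r)^2)$. The last term is negligible because $\bE_\rB\|u\|_\infty^4\preceq(N+r)^2$. This proves the bound for $K_2'$ in Lemma~\ref{lem:clusters}.

\section{The three-body cluster}\label{app:three}

We prove the bound for $K_3$ in Lemma~\ref{lem:clusters}. The function $\Theta(x)=M^3\sum_{n\in\mathbb Z^3}(1+M|x+n|)^{-4}$ satisfies
\begin{equation}\label{eq:B1}
\int_\Lambda\Theta\lesssim1,\qquad\Theta(x+y)\le(1+M|y|)^4\,\Theta(x).
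\end{equation}
Since $C_p=\lambda_0\chi_p(1+e_pC_p)$, Poisson summation and \eqref{eq:cov} show
\[
|\bE_\rB\overline{\psi(x)}\psi(y)|\lesssim N+\Theta(y-x),\qquad|\bE_\rB\psi(x)\psi(y)|\lesssim N .
\]
We apply Wick's theorem and Penrose's inequality in \eqref{eq:Kdef}. It then suffices to show that, for every permutation $\pi$ of $\{1,2,3\}$,
\begin{equation}\label{eq:B2}
\int_{\Lambda^3}\mathbb E\Big[\phi_{12}\phi_{23}\prod_{i=1}^3\big(N+\Theta(\xi_i)\big)\Big]\de X\lesssim N^3(R\beta)^2,\qquad\xi_i=\omega_i(\beta)-\omega_{\pi(i)}(0).
\end{equation}

Divide $[0,\beta]$ into $J=\lceil\beta M^2\rceil$ intervals $I_1,\dots,I_J$ of length $\tau\sim M^{-2}$. We bound $\phi_{12}\phi_{23}$ by the sum over $k,l$ of the indicator that the paths $1,2$ collide in $I_k$ and the paths $2,3$ collide in $I_l$. By relabeling, we may assume $k\le l$.

Let $\tilde\omega_i$ be the path that is constant on $I_k$ and $I_l$ and has the increments of $B_i$ elsewhere. We translate these paths such that $\tilde\omega_1=\tilde\omega_2$ on $I_k$ and $\tilde\omega_2=\tilde\omega_3$ on $I_l$, and put $\tilde\xi_i=\tilde\omega_i(\beta)-\tilde\omega_{\pi(i)}(0)$. Let $D$ be the sum of the oscillations of the three paths on $I_k$ and $I_l$. If the two collisions occur, then $\xi_i=\tilde\xi_i+O(R+D)$ modulo $\mathbb Z^3$. By \eqref{eq:B1}, we can replace $\xi_i$ by $\tilde\xi_i$ at the cost of a factor $C(1+MD)^{12}$.

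We now integrate over the starting points with Lemma~\ref{lem:paths}(a). The resulting factors and $D$ depend only on the increments in $I_k\cup I_l$, so they are independent of $\tilde\xi$. By H\"older's inequality, the term with indices $k,l$ is at most
\begin{equation}\label{eq:B3}
C(R\tau)^2\,\mathbb E\prod_{i=1}^3\big(N+\Theta(\tilde\xi_i+\zeta_i)\big).
\end{equation}
Here we used \eqref{eq:B1} again to add independent Gaussians $\zeta_i$ with the law of $B_1(\tau)$.

Let $y_i$ be the increment of $B_i$ between $I_k$ and $I_l$. Relative to $\tilde\omega_2$ on $I_k$, the positions of the three paths are $(0,0,y_2-y_3)$ on $I_k$ and $(y_1,y_2,y_2)$ on $I_l$. The increments before $I_k$ and after $I_l$ each enter exactly one $\tilde\xi_i$. Every Cartesian component of $(\tilde\xi_i+\zeta_i)_{i=1}^3$ therefore has the covariance matrix
\[
\Sigma=2t_1\one+2t_2LL^{\mathsf T},\qquad t_1=(k+J-l)\tau,\quad t_2=[l-k-1]_+\tau .
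\]
Here $L$ depends only on $\pi$, and $(Ly)_i$ is the position of path $i$ on $I_l$ minus that of path $\pi(i)$ on $I_k$.

The variable $y_1$ occurs only in the first row of $L$. There is also a $j\in\{2,3\}$ with $\pi(j)\in\{1,2\}$, and then $(Ly)_j=y_2$. Hence $L$ has rank at least two. Since $t_1+t_2\ge\beta/2$, two eigenvalues of $\Sigma$ are $\sim\beta$ and the third is $\gtrsim t_1$. By interlacing, each principal minor of size $n\ge1$ is $\gtrsim\beta^{n-1}t_1$. The joint density on the torus of any $n$ of the variables $\tilde\xi_i+\zeta_i$ is thus $O(N^n(\beta/t_1)^{3/2})$.

Expanding the product and using $\int\Theta\lesssim1$, we bound \eqref{eq:B3} by $C(R\tau)^2N^3(\beta/t_1)^{3/2}$. Finally,
\[
\sum_{k\le l}\Big(\frac\beta{t_1}\Big)^{3/2}=\sum_{j=1}^Jj\Big(\frac Jj\Big)^{3/2}\lesssim J^2 .
\]
This proves \eqref{eq:B2}. Since $N^3(R\beta)^2\sim N^{-1/3}$, the proof of Lemma~\ref{lem:clusters} is complete.

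\end{document}
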